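\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\A{{\mathcal A}}
\def\I{{\mathcal I}}
\def\div{\mathrm{div}\,}
\def\dist{\mathrm{dist}}
\def\per{\mathrm{Per}}
\def\var{\mathrm{Var}}
\def\tr{\mathrm{tr}\,}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Convexity of optimal shapes in a box]{On the convexity of optimal shapes for the first eigenvalue in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem
$$\min\big\{\lambda_1(\Omega)\ :\ |\Omega|=m,\ \Omega\subset D\big\}$$
for the first Dirichlet eigenvalue in a bounded open set $D\subset\R^N$. Henrot asked whether the optimal sets are convex when $D$ is convex, and star-shaped when $D$ is star-shaped. We prove that in a convex box every optimal set is convex, for every $m$ and in every dimension. The star-shaped statement turns out to be false for all $N\ge2$.
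\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

One of the simplest spectral optimization problems with a geometric constraint is
\begin{equation}\label{pb}
\min\big\{\lambda_1(\Omega)\ :\ |\Omega|=m,\ \Omega\in\A(D)\big\}.
\end{equation}
Here $D\subset\R^N$ is bounded and open, $0<m<|D|$, $\A(D)$ is the class of quasi-open subsets of $D$, and $\lambda_1$ is the first eigenvalue of the Dirichlet Laplacian. If a ball of measure $m$ fits into $D$, it is optimal by the Faber--Krahn inequality. For larger $m$ a solution still exists \cite{bdm}. Its eigenfunction is locally Lipschitz \cite{bhp}, and its free boundary is smooth outside a small singular set \cite{brla}; see \cite{lp} for a survey. Much less is known about its global geometry. An open problem in Henrot's book \cite[Section 3.4]{he} asks whether the solutions are convex if $D$ is convex, and star-shaped if $D$ is star-shaped. We know of no published answer, even for $N=2$.

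The corresponding question for the perimeter has a longer history. Stredulinsky and Ziemer \cite{sz} proved convexity in the plane, and in higher dimension under an additional condition on $D$. For volumes not smaller than that of the Cheeger set, convexity follows from \cite{acc}, \cite{ac}. In that range the volume constraint can be replaced by a linear penalization, and the optimal sets are level sets of solutions of convex variational problems. No such reduction is known for \eqref{pb}. The theorem of Brascamp and Lieb \cite{bl} does not help either: it gives the log-concavity of the eigenfunction only when the domain is already known to be convex.

In this paper we answer both questions. \emph{If $D$ is convex, every solution of \eqref{pb} is convex} (Theorem \ref{main}), with no restriction on $N$, on $m$ or on the smoothness of $D$. \emph{For every $N\ge2$ there are a star-shaped $D$ and a value of $m$ for which no solution is star-shaped} (Theorem \ref{star}).

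Buttazzo and Wagner \cite{bw} study rescaled problems such as
\begin{equation}\label{resc}
\min\big\{|\Omega|^\alpha\lambda_1(\Omega)\ :\ \Omega\in\A(D)\big\},\qquad0<\alpha<2/N.
\end{equation}
They treat the unknown set as the positivity set of a function, and extract information by replacing this function with a better one. Their replacement is local and gives regularity. Ours is global: for a given $u\ge0$ we find a \emph{log-concave} function $u_*$, supported in the convex hull of the support of $u$, such that
$$\int u_*^2\,dx=\int u^2\,dx,\qquad|\{u_*>0\}|\le|\{u>0\}|,\qquad\int|\nabla u_*|^2\,dx\le\int|\nabla u|^2\,dx,$$
and the last inequality is strict unless $u_*=u$ (Theorem \ref{func}). It is also observed in \cite{bw} that the rescaled optimal sets cannot fill a conical point of the box. This mechanism, applied to \eqref{resc}, produces our counterexample.

To find $u_*$ we add one variable and prove a similar statement for sets and an exponentially weighted perimeter (Theorem \ref{set}). Convex competitors with the same volume and a smaller perimeter were studied in \cite{fz}. The essential feature of ours is that it is smaller than the given set in the convex order, so it stays inside every convex box containing that set. It is itself the positivity set of a function, which solves a convex minimization problem.

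Several ideas come from elsewhere. The convex order appears as the optimality condition for a convexity constraint in \cite{rc} and in the log-concave projection of \cite{dss}. The regularization in Section \ref{sec3} is the one behind the Wasserstein projection in the convex order \cite{gj}. We localize on the faces of a convex function, in the spirit of \cite{cd} and \cite{kl}. On each face we use Gromov's transport proof of the isoperimetric inequality, made quantitative along the lines of \cite{fmp}. Passing from sets to functions through one more variable is familiar from Gaussian isoperimetry \cite{bob}.

Some extensions and open problems are collected in the last section.

\section{Preliminaries on convex order and log-concave measures}\label{sec2}

For capacity and quasi-open sets we refer to \cite{bb}, \cite{he}. We need only the following facts.
\begin{itemize}
\item A bounded quasi-open set of positive measure has a first eigenfunction $u\ge0$ with $\int u^2\,dx=1$. It satisfies $\|u\|_\infty\le C(N)\lambda_1^{N/4}$ and $-\Delta u\le\lambda_1u$ in $\R^N$.
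\item A bounded quasi-open set is the positivity set of a nonnegative function in $H^1(\R^N)$. If a function in $H^1(\R^N)$ vanishes a.e.\ outside a bounded Lipschitz open set $A$, it belongs to $H^1_0(A)$, and so vanishes quasi-everywhere outside $A$.
\end{itemize}

Let $\mu,\mu'$ be compactly supported probability measures on $\R^n$. We write $\mu\preceq\mu'$ (\emph{convex order}) if $\int\varphi\,d\mu\le\int\varphi\,d\mu'$ for all convex $\varphi:\R^n\to\R$; it suffices to test Lipschitz $\varphi$. We denote by $W(\mu,\mu')$ the least value of $\E|X-X'|$ among random vectors with laws $\mu$ and $\mu'$, and we set $\var\,\mu=\frac12\iint|x-x'|^2\,d\mu\,d\mu$. A measure $\sigma$ is \emph{log-concave} if
\begin{equation}\label{lc}
\sigma\big((1-t)A_0+tA_1\big)\ge\sigma(A_0)^{1-t}\sigma(A_1)^t
\end{equation}
for all compact $A_0,A_1$ and $0<t<1$. The normalized restriction of a measure $\sigma$ to a set $L$ is written $\sigma_L$. The following results are classical.
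\begin{itemize}
\item (Strassen \cite{st}.) If $\mu\preceq\mu'$, there are random vectors $X,X'$ with laws $\mu,\mu'$ such that $\E[X'|X]=X$.
\item (Pr\'ekopa and Borell, see \cite{bo}.) A probability measure is log-concave if and only if it has the form $e^{-V}\mathcal H^k|_U$, with $U$ a relatively open convex subset of an affine $k$-plane and $V:U\to\R$ convex. Marginals and weak limits of such measures are log-concave.
\item (Alexandrov, see \cite{vi}.) A convex function $g$ has a second order expansion almost everywhere. Its Hessian $D^2g$ in this sense is the density of the absolutely continuous part of the nonnegative matrix measure $D(\nabla g)$. Moreover $\int_{\{\nabla g\in A\}}\det D^2g\,dx\le|A|$ for Borel sets $A$.
\item (Brenier and McCann, see \cite{vi}.) If $\mu$ is absolutely continuous, some gradient $\nabla\Phi$ of a convex function pushes $\mu$ to $\mu'$, and any such gradient induces the unique optimal plan for the quadratic cost. One may take $\Phi$ finite on $\R^n$, with gradient in the convex hull of the support of $\mu'$. If $\mu,\mu'$ have densities $\rho,\rho'$, then $\rho=\rho'(\nabla\Phi)\det D^2\Phi$ holds $\mu$-a.e. Weak limits of optimal plans with equibounded supports are optimal.
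\end{itemize}

Up to the end of Section \ref{sec4} we fix the open ball $B=B_\ell(0)\subset\R^n$ and a measure
$$dw=w_0\,e^{\omega\cdot x}\,dx,\qquad w_0>0,\quad\omega\in\R^n.$$
The associated perimeter of a bounded set is
$$\per_w(E)=\sup\Big\{\int_E(\div Z+\omega\cdot Z)\,dw\ :\ Z\in C^1(\R^n;\R^n),\ |Z|\le1\Big\}.$$
When finite, it is the integral of $w_0e^{\omega\cdot x}$ over the reduced boundary of $E$.

We prove two auxiliary lemmas. The first one uses the generalized geodesics of \cite{ags}.

\begin{lemma}\label{disint}
Let $g:\R^n\to\R$ be convex and Lipschitz. Let $\gamma$ be the image of $w|_B$ under $\nabla g$, and let $w|_B=\int\sigma^p\,d\gamma(p)$ be the disintegration into probability measures $\sigma^p$ concentrated on $B\cap\{\nabla g=p\}$. Then $\sigma^p$ is log-concave for $\gamma$-a.e.\ $p$.
\end{lemma}

\begin{proof}
Multiplication by $e^{\omega\cdot x}$ preserves log-concavity, so we may assume that $w$ is the Lebesgue measure. By approximation from outside, it suffices to prove \eqref{lc} when $t$ is rational and $A_0,A_1\subset B$ are finite unions of closed rational cubes. There are countably many such choices. We fix one and set $A_t=(1-t)A_0+tA_1$.

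If \eqref{lc} fails on a set of positive $\gamma$ measure, there are a Borel set $S$ with $\gamma(S)>0$ and positive constants $a_0,a_1,a$ such that
$$\sigma^p(A_i)\ge a_i\quad(i=0,1),\qquad\sigma^p(A_t)\le a<a_t:=a_0^{1-t}a_1^t\qquad\forall p\in S.$$
The measure $\mu_i=\int_S\sigma^p_{A_i}\,d\gamma(p)$ has density at most $1/a_i$, and $\nabla g$ pushes it to $\gamma|_S$. Let $\gamma_j$ be mollifications of $\gamma|_S$, and let $\nabla\Phi_{i,j}$ be the Brenier map from $\gamma_j\,dp$ to $\mu_i$. Then $\det D^2\Phi_{i,j}\ge a_i\gamma_j$ a.e. By the concavity of $\log\det$, the function $\Phi_{t,j}=(1-t)\Phi_{0,j}+t\Phi_{1,j}$ satisfies $\det D^2\Phi_{t,j}\ge a_t\gamma_j$. Hence the image of $\gamma_j\,dp$ under $\nabla\Phi_{t,j}$ has density at most $1/a_t$.

Along a subsequence, the images of $\gamma_j\,dp$ under $(\mathrm{id},\nabla\Phi_{0,j},\nabla\Phi_{1,j})$ converge to a measure on triples $(p,x_0,x_1)$. By the stability and uniqueness of optimal plans, $p=\nabla g(x_0)=\nabla g(x_1)$ for almost every triple. Thus $p\in\partial g(x_t)$, where $x_t=(1-t)x_0+tx_1\in A_t$. The distribution of $x_t$ has density at most $1/a_t$; in particular $p=\nabla g(x_t)$ almost everywhere. It follows that
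$$\gamma(S)\le\frac1{a_t}\big|A_t\cap\{\nabla g\in S\}\big|\le\frac a{a_t}\gamma(S),$$
a contradiction.
\end{proof}

The second lemma is an isoperimetric inequality with a remainder term.

\begin{lemma}\label{cell}
Let $\sigma$ be a log-concave probability measure concentrated on $B$. Let $L$ be an open convex subset of a ball $B_R(z)$, and let $f\in C^1(\R^n)$ be nonnegative. Assume that $a=\int f\,d\sigma$ and $b=\sigma(L)$ are positive, and define $\delta$ by
\begin{equation}\label{delta}
a\delta=\int\big(R|\nabla f|+(x-z)\cdot\nabla f-f\log f\big)\,d\sigma+a\log\frac ab.
\end{equation}
Then $\delta\ge0$, and the measure $\mu=f\sigma/a$ satisfies
$$\var\,\mu\le\var\,\sigma_L+C(n)\,\ell^2\sqrt\delta.$$
\end{lemma}

\begin{proof}
Write $\sigma=e^{-V}\mathcal H^k|_U$. The case $k=0$ is immediate, so we let $k\ge1$ and identify the plane of $U$ with $\R^k$. For $x\in U$ the function $H(x,\xi)=\sup_{y\in L\cap U}(x-y)\cdot\xi$ is sublinear in $\xi$, and $|H(x,\xi)|\le2\ell|\xi|$. For Lipschitz $\psi\ge0$ on $U$ we set
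$$\I(\psi)=\int\big(H(x,\nabla\psi)-\psi\log\psi\big)\,d\sigma+A\log\frac Ab,\qquad A=\int\psi\,d\sigma.$$
Since $L\subset B_R(z)$, we have $\I(f)\le a\delta$.

{\it Step 1: $\I\ge0$.} Let $A>0$, and let $T=\nabla\Phi$ be the Brenier map from $\psi\sigma/A$ to $\sigma_L$, with values in $\overline{L\cap U}$. The convexity of $V$ and the Jacobian equation give
$$-\nabla V\cdot(T-x)\ge V-V(T)=\log\frac{b\psi}A-\log\det D^2\Phi\qquad\psi\sigma\hbox{-a.e.}$$
Take $\chi=\min\{1,(\dist(\cdot,\partial U)/\eps-1)_+\}$. The distance is concave on $\overline U$, so $\nabla\chi\cdot(T-x)\ge-2$ on the layer $\{0<\chi<1\}$, whose measure tends to zero with $\eps$. Denote by $\Delta^s\Phi\ge0$ the singular part of the distributional Laplacian. Integration by parts gives
\begin{align*}
\int\chi\nabla\psi\cdot(x-T)\,d\sigma={}&\int\chi\psi\big(\tr D^2\Phi-k-\nabla V\cdot(T-x)\big)\,d\sigma\\
&+\int_U\chi\psi e^{-V}\,d\Delta^s\Phi+\int\psi\nabla\chi\cdot(T-x)\,d\sigma.
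\end{align*}
Put $\theta(M)=\tr M-k-\log\det M\ge0$. Letting $\eps\to0$ we obtain
$$\I(\psi)\ge\int\psi\,\theta(D^2\Phi)\,d\sigma+\int_U\psi e^{-V}\,d\Delta^s\Phi\ge0.$$
From now on $T$ is the map corresponding to $\psi=f$. For positive definite $M$ we have $|M-I|\le C(n)(\theta(M)+\sqrt{\theta(M)})$. Therefore, if $\varrho=fe^{-V}/a$ is the density of $\mu$,
\begin{equation}\label{DT}
\int_U\varrho\,d|D(T-\mathrm{id})|\le C(n)(\delta+\sqrt\delta).
\end{equation}

{\it Step 2: a Poincar\'e inequality up to an error.} Let
$$\mathsf h(s)=-s\log s-(1-s)\log(1-s)\ge2s(1-s).$$
If $0\le\phi\le1$ is Lipschitz, the inequality $\I(f\phi)+\I(f(1-\phi))\ge0$ and the sublinearity of $H$ give
$$\mathsf h\Big(\int\phi\,d\mu\Big)\le\delta+4\ell\int|\nabla\phi|\,d\mu+\int\mathsf h(\phi)\,d\mu.$$
Given a Lipschitz function $u$ with $|u|\le2\ell$, we apply this to $\phi=\min\{1,(u-s)_+/\eps\}$ and integrate over $s\in(-2\ell,2\ell)$. The last term contributes at most $\eps$. As $\eps\to0$ we get
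\begin{align*}
\iint|u(x)-u(x')|\,d\mu\,d\mu&=2\int\mu\{u>s\}\,\mu\{u\le s\}\,ds\\
&\le4\ell\delta+4\ell\int_U\varrho\,d|Du|.
\end{align*}
Since $\varrho$ is bounded and continuous in $U$, strict approximation extends this inequality to all $u\in BV(U)$ with $|u|\le2\ell$. We apply it to the components of $T-\mathrm{id}$ and use \eqref{DT}:
\begin{align*}
2\var\,\mu-2\var\,\sigma_L&=\iint\big(|x-x'|^2-|Tx-Tx'|^2\big)\,d\mu\,d\mu\\
&\le4\ell\iint|(Tx-x)-(Tx'-x')|\,d\mu\,d\mu\le C(n)\ell^2(\delta+\sqrt\delta).
\end{align*}
This proves the lemma if $\delta\le1$. For $\delta>1$ we simply use $\var\,\mu\le\ell^2$.
\end{proof}

\section{Existence of a convex competitor}\label{sec3}

This section and the next one contain the proof of the following result.

\begin{theorem}\label{set}
Let $E$ be a set of positive measure and finite perimeter, compactly contained in $B$. There is an open convex set $K\subset B$ such that $w(K)=w(E)$, $w_K\preceq w_E$, and
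$$\per_w(K)\le\per_w(E)-c(n)\,\frac{w(E)^2}{\per_w(E)}\,\frac{W(w_E,w_K)^{10}}{\ell^{12}}.$$
The constant $c(n)>0$ does not depend on $w$.
\end{theorem}

We first work with a smooth density in place of $E$. Fix $\tau>0$ and $f\in C^\infty_c(B)$ with $0\le f\le1$ and $\int f\,dw=1$. For a convex Lipschitz function $g$ on $\R^n$ consider its Moreau envelope
$$g_\tau(y)=\min_x\Big\{g(x)+\frac{|y-x|^2}{2\tau}\Big\},$$
and let $\pi(y)$ be the minimum point. Recall that $g_\tau\le g$ is convex and of class $C^{1,1}$, that $\pi=\mathrm{id}-\tau\nabla g_\tau$ is $1$-Lipschitz, and that $\pi(y)=x$ if and only if $(y-x)/\tau\in\partial g(x)$. We set
$$v_g(y)=-g_\tau(y)-\frac{|y|^2}2,\qquad J(g)=\int fg\,dw+\int(v_g)_+\,dw.$$

\begin{lemma}\label{exist}
The functional $J$ has a minimizer $g$ among convex Lipschitz functions, and $\{v_g>0\}\subset B$.
\end{lemma}

\begin{proof}
Let $\bar g=\max\{g,-\ell^2/2\}$ and $s=(-\ell^2/2-g_\tau)_+$. Then $\bar g-g\le s$ and
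$$v_{\bar g}\le\min\{v_g,(\ell^2-|y|^2)/2\}=v_g-s.$$
Hence $(v_{\bar g})_+\le(v_g)_+-s$ in $B$, and $(v_{\bar g})_+=0$ outside $B$. Since $f\le1_B$,
\begin{equation}\label{trunc}
J(\bar g)\le J(g)-\int_{\R^n\setminus B}(v_g)_+\,dw.
\end{equation}
So we may restrict ourselves to functions with $g\ge-\ell^2/2$ and $J(g)\le J(0)=0$. Such a function is nonpositive at some point of $B$. Therefore $-\ell^2/2\le g_\tau\le9\ell^2/(2\tau)$ in $2B$, and $|\nabla g_\tau|\le\Lambda$ in $B$ for some $\Lambda=\Lambda(\ell,\tau)$.

The function $\inf_z\{g(z)+\Lambda|\cdot-z|\}$ is convex and $\Lambda$-Lipschitz, and lies between $-\ell^2/2$ and $g$. As infimal convolutions commute, its Moreau envelope equals $g_\tau$ in $B$. Thus it does not have a larger cost than $g$. The Ascoli--Arzel\`a theorem now gives a minimizer, and the inclusion follows from \eqref{trunc}.
\end{proof}

We fix a minimizer $g$ and write
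$$v=v_g,\qquad K=\{v>0\}.$$
The function $v$ is strictly concave, so $K$ is convex and $|\{v=0\}|=0$. The first variation of $J$ gives the following information.

\begin{lemma}\label{first}
We have $w(K)=1$. There are random vectors $X$ and $Y$, with laws $fw$ and $w_K$, such that $P=\nabla g_\tau(Y)$ satisfies almost surely
\begin{equation}\label{mart}
\E[X|Y]=\pi(Y)=Y-\tau P,\qquad\nabla g(X)=P.
\end{equation}
Moreover
\begin{equation}\label{energy}
\int_K(1-f)v\,dw+\frac\tau2\,\E|P|^2\le\frac{\ell^2}2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be convex and Lipschitz, let $g^t=(1-t)g+t\varphi$ for $0<t<1$, and let $\pi^t$ be the corresponding minimum point. The quotient $((g^t)_\tau-g_\tau)/t$ lies between $(\varphi-g)\circ\pi^t$ and $(\varphi-g)\circ\pi$, and $\pi^t\to\pi$ locally uniformly as $t\to0$. Minimality thus gives
$$\int f(\varphi-g)\,dw\ge\int_K(\varphi-g)\circ\pi\,dw.$$
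Using $g+\varphi$ and $0$ in place of $\varphi$, we find $\int f\varphi\,dw\ge\int_K\varphi\circ\pi\,dw$, with equality for $\varphi=g$. Constant functions give $w(K)=1$. Strassen's theorem, applied to $fw$ and the image of $w_K$ under $\pi$, gives $X$ and $Y$ with $\E[X|Y]=\pi(Y)$.

Since $P\in\partial g(\pi(Y))$, we have $g(X)\ge g(\pi(Y))+P\cdot(X-\pi(Y))$. The two sides have the same expectation, so they are equal almost surely. Thus $P\in\partial g(X)$, and \eqref{mart} follows because $X$ has a density.

Finally, $v\le0$ outside $K$, so that $\int_K(1-f)v\,dw\le\E v(Y)-\E v(X)$. We obtain \eqref{energy} from
$$\E v(Y)\le-\E g(\pi(Y))-\frac\tau2\E|P|^2,\qquad-\E v(X)\le\E g(X)+\frac{\ell^2}2$$
and the equality $\E g(\pi(Y))=\E g(X)$.
\end{proof}

Each slope of $g$ determines a ball containing $K$. For $p\in\partial g(x)$ we set
\begin{equation}\label{R}
R(p)^2=(1+\tau)|p|^2+2\big(x\cdot p-g(x)\big),
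\end{equation}
a quantity which does not depend on the choice of $x$. Taking Moreau envelopes in the inequality $g\ge g(x)+p\cdot(\,\cdot-x)$ we get
\begin{equation}\label{balls}
2v(y)+|y+p|^2\le R(p)^2\quad\forall y\in\R^n,\qquad\hbox{with equality if }p=\nabla g_\tau(y).
\end{equation}
In particular $K\subset B\cap B_{R(p)}(-p)$. Since $w(K)=1$, it follows that $R(p)\ge R_0$, where $R_0>0$ depends only on $w$ and $B$. If $p=\nabla g_\tau(y)$ with $y\in K$, and $q$ is any other slope, \eqref{balls} and the triangle inequality give $R(p)\le R(q)+|p-q|$. Hence
\begin{equation}\label{lip}
|R(p)-R(q)|\le|p-q|\qquad\forall p,q\in\nabla g_\tau(K).
\end{equation}

\section{The perimeter of the competitor}\label{sec4}

We keep the notation of Section \ref{sec3}. Our first step is to compare second derivatives at $Y$ and at $X$. Set $M(y)=\E[D^2g(X)\,|\,Y=y]$.

\begin{lemma}\label{hess}
For a.e.\ $y\in K$ we have
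$$D^2g_\tau(y)\le M(y),\qquad e^{-\tau\,\tr M(y)}\le\det D\pi(y)\le1.$$
\end{lemma}

\begin{proof}
Write $p=\nabla g_\tau(y)$ and $M=M(y)$. In finite dimension, the mean of an integrable random vector belongs to the convex hull of any set in which the vector lies almost surely. So, by \eqref{mart}, for a.e.\ $y$ there is a finite convex combination
$$(\pi(y),M)=\sum_it_i\big(x_i,D^2g(x_i)\big),$$
where $g$ has a second order expansion at each $x_i$ and $\nabla g(x_i)=p$. Since $g$ is affine on the convex hull of the $x_i$,
$$g(\pi(y)+\xi)\le\sum_it_i\,g(x_i+\xi)=g(\pi(y))+p\cdot\xi+\tfrac12M\xi\cdot\xi+o(|\xi|^2).$$
Consequently
\begin{align*}
g_\tau(y+\xi+\tau M\xi)&\le g(\pi(y)+\xi)+\tfrac\tau2|p+M\xi|^2\\
&\le g_\tau(y)+p\cdot(\xi+\tau M\xi)+\tfrac12(M+\tau M^2)\xi\cdot\xi+o(|\xi|^2).
\end{align*}
This means that $D^2g_\tau(y)\le M(I+\tau M)^{-1}$, and therefore $(I+\tau M)^{-1}\le D\pi(y)\le I$. Both claims follow.
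\end{proof}

Next we introduce the vector fields
$$\zeta(y)=\frac{y+\nabla g_\tau(y)}{R(\nabla g_\tau(y))}=\frac{-\nabla v}{\sqrt{|\nabla v|^2+2v}},\qquad Z(x)=\frac{x+(1+\tau)\nabla g(x)}{R(\nabla g(x))};$$
the two expressions for $\zeta$ agree by \eqref{balls}. The field $\zeta$ is Lipschitz on $\overline K$, satisfies $|\zeta|\le1$ there, and is the outer unit normal on $\partial K$. Differentiation and the divergence theorem give
\begin{equation}\label{zeta}
\div\zeta=\frac{n+D^2g_\tau:(I-\zeta\otimes\zeta)}{R(\nabla g_\tau)},\qquad\per_w(K)=\int_K(\div\zeta+\omega\cdot\zeta)\,dw.
\end{equation}

\begin{lemma}\label{calib}
We have
$$-\int Z\cdot\nabla f\,dw\ge\per_w(K)+\tau\,\E\,\frac{\tr M(Y)}{R(P)}.$$
\end{lemma}

\begin{proof}
Let $r=R(\nabla g)\ge R_0$. By \eqref{R}, $r$ and $Z$ are smooth functions of $(x,g,\nabla g)$, so the chain rule in $BV$ applies (see \cite[Theorem 3.96]{afp}). The absolutely continuous part of $\div Z$ has density
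\begin{equation}\label{ac}
\frac1r\big(n+(1+\tau)\tr D^2g-D^2g\,Z\cdot Z\big).
\end{equation}

We claim that the singular part is nonnegative in the open set $\{f>0\}$. In this set $\nabla g\in\nabla g_\tau(K)$ a.e., by \eqref{mart}. Applying \eqref{lip} to difference quotients, we obtain the inequality between measures
\begin{equation}\label{dir}
|D_er|\le|D_e\nabla g|\quad\hbox{in }\{f>0\},\qquad\forall e\in\R^n.
\end{equation}

Write the Cantor part of $D(\nabla g)$ as $A\,|D^c\nabla g|$, with $A$ symmetric and nonnegative. The Cantor part of $Dr$ is $AZ\,|D^c\nabla g|$. So \eqref{dir} says that $|Z\cdot Ae|\le|Ae|$ for all $e$, at $|D^c\nabla g|$-a.e.\ point. The projection of $Z$ on the range of $A$ thus has length at most one, and $AZ\cdot Z\le\tr A$. The Cantor part of $\div Z$ has density $((1+\tau)\tr A-AZ\cdot Z)/r$, which is nonnegative.

On the jump set, with normal $\nu$, the traces of $\nabla g$ satisfy $p_+-p_-=\kappa\nu$ with $\kappa>0$. From the definitions of $r$ and $Z$,
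$$(r_+Z_+-r_-Z_-)\cdot\nu=(1+\tau)\kappa,\qquad(r_+Z_++r_-Z_-)\cdot\nu=\frac{r_+^2-r_-^2}\kappa.$$
Solving for $Z_\pm\cdot\nu$ we find
$$(Z_+-Z_-)\cdot\nu=\frac{r_++r_-}{2\kappa\,r_+r_-}\Big((1+\tau)\kappa^2-(r_+-r_-)^2\Big).$$
This is nonnegative, because $|r_+-r_-|\le\kappa$ by \eqref{dir}. The claim is proved.

Now $Z(X)-\zeta(Y)=(X-\pi(Y))/R(P)$. This vector has zero mean given $Y$. It lies in the kernel of $D^2g(X)$, since $g$ is affine between $X$ and $\pi(Y)$. We integrate by parts, drop the singular part, use \eqref{ac}, and condition on $Y$. The result is
$$-\int Z\cdot\nabla f\,dw\ge\E\Big[\frac{n+\tau\,\tr M+M:(I-\zeta\otimes\zeta)}{R(P)}+\omega\cdot\zeta\Big],$$
with $M$ and $\zeta$ evaluated at $Y$. As $I-\zeta\otimes\zeta\ge0$, we conclude by Lemma \ref{hess} and \eqref{zeta}.
\end{proof}

To obtain a strict decrease of the perimeter we must know that the radii are not too large. Let
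$$\eps=\frac{W(fw,w_K)}{2\ell},\qquad\hbox{so that}\qquad\eps\le\int_K(1-f)\,dw\le1.$$
Note that $\eps>0$, since $f$ is continuous and $1_K$ is not.

\begin{lemma}\label{tail}
If $\Lambda=14\,\ell^2\eps^{-6}\,\per_w(K)$, then $\PP\{R(P)>\Lambda\}\le2\eps^2$.
\end{lemma}

\begin{proof}
The function $F(s)=w(\{v>s\})$ is log-concave on $[0,+\infty)$, and $F(0)=1$. Let $s_0=\ell^2/\eps$. By \eqref{energy} we have $\int_{\{v>s_0\}}(1-f)\,dw\le\eps/2$, whence $F(s_0)\le1-\eps/2$. For $s_1=2\ell^2/\eps^4$ it follows that
$$F(s_1)\le F(s_0)^{s_1/s_0}\le e^{-1/\eps^2}\le\eps^2.$$

Constant fields in the definition of $\per_w$ give $|\omega|\le\per_w(K)$. By \eqref{zeta} we then have $\int_K\div\zeta\,dw\le2\per_w(K)$, and also $\div\zeta\ge1/R$ in $K$, where $R=R(\nabla g_\tau)$. Since $R=-\nabla v\cdot\zeta+2v/R$, an integration by parts yields
\begin{align*}
\int_{\{0<v\le s_1\}}R\,dw&\le\int_K\min\{v,s_1\}(\div\zeta+\omega\cdot\zeta)\,dw+2s_1\int_K\div\zeta\,dw\\
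&\le7s_1\per_w(K)=\eps^2\Lambda.
\end{align*}
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{set}]
We first complete the estimates for fixed $f$ and $\tau$. Let $\sigma^p$ and $\gamma$ be as in Lemma \ref{disint}, and put
$$L_p=K-\tau p,\qquad a(p)=\int f\,d\sigma^p,\qquad b(p)=\sigma^p(L_p).$$
By \eqref{mart} the law of $P$ is $a\gamma$, and the law of $X$ given $P=p$ is $f\sigma^p/a(p)$. Also $\pi(Y)\in B$ almost surely. For a.e.\ $x$ the only point of $\pi^{-1}(x)$ is $x+\tau\nabla g(x)$. Hence the area formula gives, for every Borel function $\Psi\ge0$,
$$\E\big[\Psi(\pi(Y),P)\,e^{-\tau\omega\cdot P}\det D\pi(Y)\big]=\int\!\!\int_{L_p}\Psi(x,p)\,d\sigma^p(x)\,d\gamma(p).$$
Let $j(p)=\E[\det D\pi(Y)\,|\,P=p]\in(0,1]$. We deduce that, for $a\gamma$-a.e.\ $p$, we have $b=a\,j\,e^{-\tau\omega\cdot p}$, and the law of $\pi(Y)$ given $P=p$ is bounded from below by $j(p)\sigma^p_{L_p}$. With Lemma \ref{hess} and Jensen's inequality this gives
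\begin{align}
\log\frac{a(p)}{b(p)}&\le\tau\,\omega\cdot p+\tau\,\E[\tr M(Y)\,|\,P=p],\label{ab}\\
\var(\pi(Y)\,|\,P=p)&\ge\var\,\sigma^p_{L_p}-\ell^2(1-j(p)).\label{varpi}
\end{align}

We apply Lemma \ref{cell} to $\sigma^p$ and $L_p$, with $R=R(p)$ and $z=-(1+\tau)p$. Call $\delta(p)\ge0$ the resulting number. We divide \eqref{delta} by $R(p)$ and integrate with respect to $\gamma$. The values of $p$ with $a(p)=0$ play no role, because $\nabla f=0$ where $f=0$. We get
$$\E\,\frac{\delta(P)}{R(P)}=\int\Big(|\nabla f|+Z\cdot\nabla f-\frac{f\log f}{R(\nabla g)}\Big)\,dw+\E\,\frac{\log(a(P)/b(P))}{R(P)}.$$
By \eqref{energy} we have $\tau(\E|P|^2)^{1/2}\le\ell\sqrt\tau$. Lemma \ref{calib} and \eqref{ab} then give
\begin{equation}\label{Theta}
0\le\E\,\frac{\delta(P)}{R(P)}\le\Theta,
\end{equation}
where
$$\Theta=\int|\nabla f|\,dw-\per_w(K)+\frac1{R_0}\Big(\int|f\log f|\,dw+|\omega|\ell\sqrt\tau\Big).$$

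In what follows $C_f$ denotes constants which may depend on $f$, $w$ and $B$, but not on $\tau$. Since $f$ is smooth and nonnegative, $|\nabla f|^2\le C_ff$. Therefore
\begin{align*}
\E[1-j(P)]\le\tau\,\E\,\tr D^2g(X)&\le-\tau\int(\nabla f+f\omega)\cdot\nabla g\,dw\\
&\le C_f\,\tau(\E|P|^2)^{1/2}\le C_f\sqrt\tau.
\end{align*}
By \eqref{mart}, \eqref{varpi} and Lemma \ref{cell},
\begin{align*}
\E\big[|X-\pi(Y)|^2\,\big|\,P\big]&=\var(X|P)-\var(\pi(Y)|P)\\
&\le\ell^2\min\big\{1,C(n)\sqrt{\delta(P)}\big\}+\ell^2(1-j(P)).
\end{align*}
We take expectations and distinguish whether $R(P)>\Lambda$ or not. Lemma \ref{tail} and \eqref{Theta} give
$$\ell^{-2}\,\E|X-\pi(Y)|^2\le2\eps^2+C(n)\sqrt{\Lambda\Theta}+C_f\sqrt\tau.$$
On the other hand $2\ell\eps\le\E|X-Y|\le\E|X-\pi(Y)|+\ell\sqrt\tau$, so the left hand side is at least $4\eps^2-4\sqrt\tau$. Inserting the value of $\Lambda$ we arrive at
\begin{equation}\label{final}
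\eps^5\le C(n)\,\ell\sqrt{\per_w(K)\,\Theta}+C_f\sqrt\tau.
\end{equation}

Let now $E$ be as in the statement. Multiplying $w$ by a constant we may assume that $w(E)=1$. Let $f_i$ be the convolutions of $1_E$ with even mollifiers, divided by their $w$-integrals. By Jensen's inequality these integrals are at least $1$, so $0\le f_i\le1$. Moreover
$$f_i\to1_E\hbox{ in }L^1,\qquad\int|\nabla f_i|\,dw\to\per_w(E),\qquad\int|f_i\log f_i|\,dw\to0.$$
Choose $\tau_i\to0$ such that $C_{f_i}\sqrt{\tau_i}\to0$. The corresponding convex sets $K_i\subset B$ converge in $L^1$, along a subsequence, to an open convex set $K$ with $w(K)=1$. For convex Lipschitz $\varphi$, \eqref{mart} gives
$$\int_{K_i}\varphi\,dw\le\int\varphi f_i\,dw+\mathrm{Lip}(\varphi)\,\ell\sqrt{\tau_i},$$
and hence $w_K\preceq w_E$. Finally $0\le\Theta_i=\per_w(E)-\per_w(K_i)+o(1)$. This and the lower semicontinuity of the perimeter imply
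$$\limsup_i\per_w(K_i)\le\per_w(E),\qquad\limsup_i\Theta_i\le\per_w(E)-\per_w(K).$$
It remains to pass to the limit in \eqref{final} and to take squares.
\end{proof}

\section{The case of a convex box}\label{sec5}

We apply Theorem \ref{set} in $\R^{N+1}$ with a very steep weight. The Dirichlet integral then appears as the second term in the expansion of the perimeter.

\begin{theorem}\label{func}
Let $u\in H^1(\R^N)\cap L^\infty(\R^N)$ be nonnegative, with compact support in $B_\ell(0)$ and $\int u^2\,dx=1$. There is a log-concave function $u_*\in H^1(\R^N)$ with $\int u_*^2\,dx=1$ such that
\begin{gather}
u_*^2\,dx\preceq u^2\,dx,\label{f1}\\
|\{u_*>0\}|\le|\{u>0\}|,\label{f2}\\
\int|\nabla u_*|^2\,dx\le\int|\nabla u|^2\,dx-\frac{c(N)}{\ell^{12}}\,W(u^2dx,u_*^2dx)^{10},\label{f3}
\end{gather}
where $c(N)>0$.
\end{theorem}

\begin{proof}
Let $\rho=u^2$. For $h>0$ put $\eta=e^{-1/\sqrt h}$, and consider in $\R^N\times\R$
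$$dw=h^{-1}e^{s/h}\,dx\,ds,\qquad E_h=\{(x,s)\ :\ \eta<e^{s/h}<\rho(x)\}.$$
The set $E_h$ lies between the hyperplane $s=-\sqrt h$ and the graph of the Sobolev function $h\log\max\{\rho,\eta\}$. For small $h$ it is compactly contained in the ball of radius $\ell$ of $\R^{N+1}$. We have $w(E_h)=\int(\rho-\eta)_+\,dx=1+O(\eta)$ and
$$\per_w(E_h)\le\frac1h\int\sqrt{\rho^2+h^2|\nabla\rho|^2}\,dx+O\Big(\frac\eta h\Big)\le\frac1h+2h\int|\nabla u|^2\,dx+o(h).$$
Let $K_h$ be given by Theorem \ref{set}, and let $W_h=W(w_{E_h},w_{K_h})$. Then
\begin{equation}\label{upper}
\per_w(K_h)\le\frac1h+2hA_h+o(h),\qquad A_h=\int|\nabla u|^2\,dx-\frac{c(N)}{\ell^{12}}W_h^{10}.
\end{equation}
Being convex, $K_h$ can be written as
$$K_h=\{(x,s)\ :\ \beta_h(x)<e^{s/h}<\beta_h(x)+\rho_h(x)\},$$
where $\beta_h,\rho_h\ge0$ vanish outside the projection of $K_h$. The function $\rho_h$ is the density of the marginal of $w|_{K_h}$ on $\R^N$. So it is log-concave, and $\int\rho_h\,dx=1+O(\eta)$.

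Let $\xi\in C^1_c(\R^N;\R^N)$ with $|\xi|<1/h$. We use the unit field $(h\xi,\sqrt{1-h^2|\xi|^2})$ in the definition of $\per_w(K_h)$. Together with \eqref{upper} this gives
\begin{equation}\label{dual}
\int\rho_h\Big(\div\xi-\frac{1-\sqrt{1-h^2|\xi|^2}}{h^2}\Big)\,dx\le2A_h+o(1),
\end{equation}
with $o(1)$ independent of $\xi$. Taking $|\xi|\le1$ we see that $\rho_h$ is bounded in $BV(\R^N)$. Along a sequence $h\to0$ it converges, in $L^1$ and a.e., to a log-concave probability density $\rho_*$. We set $u_*=\sqrt{\rho_*}$. Testing $w_{K_h}\preceq w_{E_h}$ with convex functions of $x$ we get \eqref{f1}.

Taking marginals does not increase $W$, so $\liminf W_h\ge W(\rho\,dx,\rho_*dx)$. If $A$ is the right hand side of \eqref{f3}, the limit of \eqref{dual} is therefore
$$\int\rho_*\Big(\div\xi-\frac{|\xi|^2}2\Big)\,dx\le2A\qquad\forall\xi\in C^1_c(\R^N;\R^N).$$
By the Riesz representation theorem in $L^2(\rho_*dx)$ we have $\nabla\rho_*=\rho_*\Xi$ with $\int\rho_*|\Xi|^2\,dx\le4A$. Hence $u_*\in H^1(\R^N)$ and \eqref{f3} holds.

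To prove \eqref{f2}, we project the upper and lower parts of $\partial K_h$ on $\R^N$ and find
$$\per_w(K_h)\ge\frac1h\int(\rho_h+2\beta_h)\,dx.$$
By \eqref{upper}, then, $\int\beta_h\,dx\to0$. For $0<q<1$ we test $w_{K_h}\preceq w_{E_h}$ with the convex function $q\,e^{(q-1)s/h}$, which gives
$$\int\big((\beta_h+\rho_h)^q-\beta_h^q\big)\,dx\le\int\rho^q\,dx.$$
By H\"older's inequality $\int\beta_h^q\,dx\to0$, and Fatou's lemma yields $\int\rho_*^q\,dx\le\int\rho^q\,dx$. Letting $q\to0$ we obtain \eqref{f2}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $D\subset\R^N$ be bounded, open and convex, and let $0<m<|D|$. Then every solution of \eqref{pb} coincides, up to a set of capacity zero, with an open convex set.
\end{theorem}

\begin{proof}
Let $\Omega$ be a solution, $u\ge0$ a normalized first eigenfunction, and $u_*$ the function given by Theorem \ref{func}. The interior $\Omega_*$ of $\{u_*>0\}$ is convex, and $u_*\in H^1_0(\Omega_*)$. Testing \eqref{f1} with the convex function $\dist(\cdot,D)$ shows that $\Omega_*\subset D$, and \eqref{f2} gives $|\Omega_*|\le m$. By \eqref{f3},
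\begin{equation}\label{gain}
\lambda_1(\Omega_*)\le\lambda_1(\Omega)-c\,W(u^2dx,u_*^2dx)^{10}
\end{equation}
for some $c>0$.

If $|\Omega_*|<m$, one of the convex sets $D\cap\{\dist(\cdot,\Omega_*)<t\}$ has measure $m$. Its first eigenvalue is strictly smaller than $\lambda_1(\Omega_*)$, which contradicts the optimality of $\Omega$. Thus $|\Omega_*|=m$, and \eqref{gain} forces $u=u_*$.

Since $u_*$ is continuous and positive in $\Omega_*$, we have $\Omega_*\subset\Omega$ quasi-everywhere. The two sets have the same measure. So a nonnegative $H^1$ function whose positivity set is $\Omega$ vanishes a.e.\ outside $\Omega_*$, and hence quasi-everywhere outside $\Omega_*$. This is the opposite inclusion.
\end{proof}

\section{The case of a star-shaped box}\label{sec6}

Let $N\ge2$ and $x=(x',x_N)$. We take a cone with a conical notch and add a small ball at its vertex:
$$D_0=\{2|x'|<x_N<1\}\setminus\{4|x'|\le x_N,\ x_N\ge1/2\},\qquad D_\eps=D_0\cup B_\eps(0).$$
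For $0<\eps<1/2$ the set $D_\eps$ is a Lipschitz domain, star-shaped with respect to the origin. When $\alpha$ is small, a solution of \eqref{resc} surrounds the notch so closely that only points very near the vertex can see all of it. On the other hand, it gains from giving up a neighborhood of the vertex. The proof compares these two effects.

\begin{theorem}\label{star}
There are $\eps\in(0,1/2)$ and $m\in(0,|D_\eps|)$ such that no solution of \eqref{pb} with $D=D_\eps$ coincides a.e.\ with a star-shaped set.
\end{theorem}

\begin{proof}
Problem \eqref{resc} has a solution by \cite[Section 3]{bw}. It suffices to find $\alpha$ and $\eps$ for which none of its solutions in $D_\eps$ is a.e.\ equal to a star-shaped set. Indeed, if $m$ is the measure of one of them, then $m<|D_\eps|$ and every solution of \eqref{pb} solves \eqref{resc}.

Fix $\alpha\le1/N$, and suppose that there are star-shaped solutions $\Omega_\eps$ for a sequence $\eps\to0$. We show that this is impossible if $\alpha$ is small. Below, $c$ and $C$ are positive constants depending only on $N$.

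Comparison with $D_0$ and the Faber--Krahn inequality give $|\Omega_\eps|\ge c$ and $\lambda_1(\Omega_\eps)\le C$. Along a subsequence the normalized eigenfunctions converge, weakly in $H^1$ and a.e., to some $u\in H^1_0(D_0)$. Let $\Omega=\{u>0\}$. Then $1_\Omega\le\liminf1_{\Omega_\eps}$ a.e.\ and $\int|\nabla u|^2\,dx\le\liminf\lambda_1(\Omega_\eps)$. The minimal value of \eqref{resc} in $D_\eps$ does not exceed the one in $D_0$. It follows that $\Omega$ solves \eqref{resc} in $D_0$, that $u$ is a first eigenfunction of $\Omega$, and that $1_{\Omega_\eps}\to1_\Omega$ in $L^1$. Hence there is $z\in\overline{D_0}$ such that
\begin{equation}\label{ss}
z+t(\Omega-z)\subset\Omega\quad\hbox{up to a null set},\qquad\forall t\in(0,1).
\end{equation}

We first prove that $|z|\le C\alpha$. By minimality,
$$\lambda_1(\Omega)\le(|D_0|/|\Omega|)^\alpha\lambda_1(D_0)\le\lambda_1(D_0)+C\alpha.$$
Let $u_0$ be the positive normalized eigenfunction of the connected set $D_0$. Since $\lambda_2(D_0)>\lambda_1(D_0)$, we get
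\begin{equation}\label{gap}
\int_{D_0\setminus\Omega}|\nabla u_0|^2\,dx\le\int|\nabla(u-u_0)|^2\,dx\le C\alpha.
\end{equation}
Consider the following subset of $D_0$:
$$\Sigma=\big\{x\ :\ 0.7<x_N<0.8,\quad x'\cdot z'\le0,\quad0<4|x'|-x_N<z_N/20\big\}.$$
Let $x\in\Sigma$ and $y=0.9\,x+0.1\,z$. Since $|x'|>0.175$ and $2|z'|\le z_N\le1$,
$$|y'|\le0.9|x'|+\frac{0.01|z'|^2}{1.8|x'|}\le0.9|x'|+0.008\,z_N.$$
Thus $4|y'|-y_N\le(0.045+0.032-0.1)z_N\le0$ and $y_N>1/2$, so that $y\notin D_0$. By \eqref{ss} we have $|\Sigma\cap\Omega|=0$. Hopf's lemma gives $|\nabla u_0|\ge c$ near the part of the lateral surface of the notch where $0.7\le x_N\le0.8$. Therefore $\int_\Sigma|\nabla u_0|^2\,dx\ge c\,z_N\ge c|z|$, and \eqref{gap} gives $|z|\le C\alpha$.

Choose $r=C_1\alpha$, with $C_1=C_1(N)$ so large that $r\ge2|z|$. For small $\alpha$, \eqref{ss} with $t=r/4$ gives $|\Omega\cap B_r(0)|\ge c\,r^N$. The function $x_N^2-4|x'|^2$ is positive in $D_0$ and its Laplacian is at most $-6$, while $-\Delta u\le C$. The maximum principle yields $u\le C|x|^2$.

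Let $0\le\chi\le1$ vanish in $B_r(0)$ and equal $1$ outside $B_{2r}(0)$, with $|\nabla\chi|\le1/r$. Testing the equation of $u$ with $\chi^2u$ we get
$$\int|\nabla(\chi u)|^2\,dx=\lambda_1(\Omega)\int\chi^2u^2\,dx+\int u^2|\nabla\chi|^2\,dx.$$
Hence $\lambda_1(\Omega\setminus\overline{B_r(0)})\le\lambda_1(\Omega)+Cr^{N+2}$. The minimality of $\Omega$ now implies
$$1\le(1-c\,r^N)^\alpha(1+Cr^{N+2}),$$
and so $\alpha\le Cr^2\le C\alpha^2$. This is false for small $\alpha$.
\end{proof}

\section{Further remarks and problems}\label{sec7}

A solution of the rescaled problem \eqref{resc} minimizes $\lambda_1$ among the subsets of $D$ with the same measure. By Theorem \ref{main} it is therefore convex whenever $D$ is convex. The same holds for the minimizers of $\lambda_1(\Omega)+\Lambda|\Omega|$. Moreover, \eqref{f1} gives $\int Vu_*^2\,dx\le\int Vu^2\,dx$ for every convex $V:\R^N\to\R$, so the proof of Theorem \ref{main} applies without change to the first eigenvalue of $-\Delta+V$. With $\omega=0$, Theorem \ref{set} gives in the same way the analogue of Theorem \ref{main} for the perimeter.

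Our argument does not tell whether the solution of \eqref{pb} in a convex box is unique up to translations. We have also made no attempt to optimize the exponent $10$ in \eqref{f3}.

Finally, the main example in \cite{bw} is the compliance
$$C(\Omega)=\max\Big\{\Big(\int u\,dx\Big)^2\ :\ u\in H^1_0(\Omega),\ \int|\nabla u|^2\,dx=1\Big\}.$$
Theorem \ref{func} does not apply to it: the case $q=1/2$ in its proof shows that $\int u_*\,dx\le\int u\,dx$, which is the wrong direction. We do not know whether the sets of maximal compliance and given measure in a convex box are convex.

\begin{thebibliography}{99}

\bibitem{ac} F. Alter, V. Caselles, {\it Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. {\bf70} (2009).

\bibitem{acc} F. Alter, V. Caselles, A. Chambolle, {\it A characterization of convex calibrable sets in $\R^N$}, Math. Ann. {\bf332} (2005).

\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara, {\it Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

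\bibitem{ags} L. Ambrosio, N. Gigli, G. Savar\'e, {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}, Birkh\"auser, 2005.

\bibitem{bob} S. Bobkov, {\it A functional form of the isoperimetric inequality for the Gaussian measure}, J. Funct. Anal. {\bf135} (1996).

\bibitem{bo} C. Borell, {\it Convex set functions in $d$-space}, Period. Math. Hungar. {\bf6} (1975).

\bibitem{bl} H. J. Brascamp, E. H. Lieb, {\it On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. {\bf22} (1976).

\bibitem{bhp} T. Brian\c con, M. Hayouni, M. Pierre, {\it Lipschitz continuity of state functions in some optimal shaping}, Calc. Var. Partial Differential Equations {\bf23} (2005).

\bibitem{brla} T. Brian\c con, J. Lamboley, {\it Regularity of the optimal shape for the first eigenvalue of the Laplacian with volume and inclusion constraints}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf26} (2009).

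\bibitem{bb} D. Bucur, G. Buttazzo, {\it Variational Methods in Shape Optimization Problems}, Birkh\"auser, 2005.

\bibitem{bdm} G. Buttazzo, G. Dal Maso, {\it An existence result for a class of shape optimization problems}, Arch. Rational Mech. Anal. {\bf122} (1993).

\bibitem{bw} G. Buttazzo, A. Wagner, {\it On some rescaled shape optimization problems}, Adv. Calc. Var. {\bf3} (2010).

\bibitem{cd} L. Caravenna, S. Daneri, {\it The disintegration of the Lebesgue measure on the faces of a convex function}, J. Funct. Anal. {\bf258} (2010).

\bibitem{dss} L. D\"umbgen, R. Samworth, D. Schuhmacher, {\it Approximation by log-concave distributions, with applications to regression}, Ann. Statist. {\bf39} (2011).

\bibitem{fmp} A. Figalli, F. Maggi, A. Pratelli, {\it A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. {\bf182} (2010).

\bibitem{fz} A. Figalli, Y. R.-Y. Zhang, {\it Strong stability of convexity with respect to the perimeter}, arXiv:2307.01633.

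\bibitem{gj} N. Gozlan, N. Juillet, {\it On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. {\bf120} (2020).

\bibitem{he} A. Henrot, {\it Extremum Problems for Eigenvalues of Elliptic Operators}, Birkh\"auser, 2006.

\bibitem{kl} B. Klartag, {\it Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. {\bf249} (2017).

\bibitem{lp} J. Lamboley, M. Pierre, {\it Regularity of optimal spectral domains}, in: Shape Optimization and Spectral Theory (A. Henrot, ed.), De Gruyter, 2017.

\bibitem{rc} J.-C. Rochet, P. Chon\'e, {\it Ironing, sweeping, and multidimensional screening}, Econometrica {\bf66} (1998).

\bibitem{st} V. Strassen, {\it The existence of probability measures with given marginals}, Ann. Math. Statist. {\bf36} (1965).

\bibitem{sz} E. Stredulinsky, W. P. Ziemer, {\it Area minimizing sets subject to a volume constraint in a convex set}, J. Geom. Anal. {\bf7} (1997).

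\bibitem{vi} C. Villani, {\it Topics in Optimal Transportation}, American Mathematical Society, 2003.

\end{thebibliography}
\end{document}
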